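# The Ising walk above four dimensions converges to a Brownian motion of random length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the Ising walk, the backbone of the high-temperature expansion, for the nearest-neighbour model in every dimension $d\ge5$. The infinite critical walk on $\mathbb Z^d$, parametrised by its number of steps, converges to Brownian motion. On the torus, the unwrapped walk converges to Brownian motion stopped at an independent time. In the high-temperature scaling window this time is exponential, as conjectured by Deng, Garoni, Grimm and Zhou. We find its law explicitly throughout the critical window, and show that it is not the conjectured half-normal law. The proofs use no lace expansion and no small parameter. They rest on a Liouville theorem for the operator which adds one step to the walk.

## 1. Introduction

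Random walk representations have been central to the study of the high-dimensional Ising model since the work of Aizenman [1]; see also [8]. They express the two-point function as a sum over paths, and for $d>4$ these paths are expected to be diffusive. For the self-avoiding walk (SAW), this is a theorem of Hara and Slade [12], proved by lace expansion. The corresponding Ising results concern correlation functions, in which paths of all lengths are summed together. They include Sakai's lace expansion for spread-out or sufficiently high-dimensional models [19] and, for all $d>4$, the near-critical bounds of Duminil-Copin and Panis [7] and the susceptibility asymptotics of Panis [17]. To our knowledge, no scaling limit for the path itself has been obtained in any dimension $d>4$.

The question is especially relevant on the torus of side $L$. It was proposed in [11, 21] that the anomalous finite-size scaling seen there is explained by a simple picture: once unwrapped, the path is a random walk with a random length of order $L^{d/2}$. Deng, Garoni, Grimm and Zhou [5, 6] analysed such random-length random walks and simulated the Ising walk. They conjectured that its length behaves like that of SAW on the complete graph [4, 20]. At fugacity $z_c-a_0L^{-\lambda}$, the length should be asymptotically exponential on the scale $L^\lambda$ when $\lambda<d/2$, and half-normal on the scale $L^{d/2}$ when $\lambda>d/2$. The closest rigorous result is due to Liu, Panis and Slade [13], who established the plateau of the Ising two-point function at a point of the critical window below $z_c$. Weakly self-avoiding walk on the torus is treated in [14, 16], and weakly coupled $|\varphi|^4$ models in [15, 18].

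Here we prove the random-length picture for the Ising walk, as an invariance principle, for all $d\ge5$. This confirms the conjectured exponential law and the conjectured growth of the mean and variance. The half-normal conjecture turns out to be false. At $z_c$, the ratio of the mean length to its standard deviation tends to $1.245\ldots$, whereas the half-normal value is $1.323\ldots$. A small discrepancy in this direction was noticed in the simulations of [5]. The proof also identifies the limit law of the magnetisation, in the form predicted in [3] and [13, Conjecture 1.5].

We view the walk as a Markov chain on the sets of edges it has examined. The main step is to show that the associated operator has only one bounded Lipschitz eigenfunction of eigenvalue one, up to scale. The argument is of Choquet–Deny type. It plays the role that the mixing theorem of Aizenman and Duminil-Copin [2] plays in [17], but it applies to graphs from which a long path has been deleted. The cluster exchange in Section 7.2 is a variant of one in [2], and the localisation there is analogous to one in [17].

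### 1.1. Outline

Section 2 defines the walk and states the main results. Section 3 introduces the step operator and states four auxiliary results. Sections 4 and 5 deduce the main theorems from these. The auxiliary results are proved in Sections 6–8.

### 1.2. Notation

Throughout, $d\ge5$. The torus $\mathbb T$ has vertex set $[-L/2,L/2)^d\cap\mathbb Z^d$ and volume $V=L^d$, and $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. We write $f\ll g$ for $f=O(g)$, and $f\asymp g$ if $f\ll g\ll f$. Constants may depend on $d$, on the sequence of fugacities, and on parameters held fixed.

Identifying an edge with its midpoint, and taking $c>0$ small, we set
$$U(x)=(1+|x|)^{2-d},\qquad U_n(x)=U(x)e^{-c|x|/\sqrt n},\qquad \|S\|_x=\sum_{e\in S}U(e-x)$$
for a set $S$ of edges. We use the following elementary bounds without comment, the last for $x\in\mathbb T$:
$$\sum_xU_n(x)\ll n,\qquad \sum_{|x|>r}U(x)^2\ll r^{4-d},\qquad U*U^2\ll U,$$
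$$n^{-1}U_n*U\ll U\wedge n^{-1},\qquad \sum_{u\in\mathbb Z^d\setminus0}U_n(x+Lu)\ll n/V .$$

## 2. The Ising walk

### 2.1. Definition

Let $z=\tanh\beta$ be the fugacity, and $z_c$ its critical value on $\mathbb Z^d$. For a set $\eta$ of edges, let $\partial\eta$ be the set of vertices of odd degree. Let $\mathcal A$ be a random set of edges of $\mathbb T$, with probability proportional to $z^{|\mathcal A|}$ among all sets satisfying $\partial\mathcal A=\{0\}\triangle\{v\}$ for some $v$.

The *Ising walk* $\mathcal T$ starts at $0$. It repeatedly moves to the smallest neighbour joined to its position by an untraversed edge of $\mathcal A$, and stops on reaching $v$. We order the vertices lexicographically. Let $|\mathcal T|$ be the number of steps, and let $\hat{\mathcal T}$ be the unwrapped walk, which makes the same steps on $\mathbb Z^d$. Walks are interpolated linearly, and paths converge in the locally uniform topology.

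### 2.2. Main results

**Theorem 2.1.** *For each $d\ge5$ there exist an infinite random walk $\mathcal T_\infty$ on $\mathbb Z^d$ and a constant $D>0$ with the following properties.*

*(i) If $z_L\to z_c$ and $z_L\le z_c+O(L^{-d/2})$, then for every $n$ the first $n$ steps of $\hat{\mathcal T}$ converge in law to those of $\mathcal T_\infty$.*

*(ii) As $N\to\infty$, the process $N^{-1/2}\mathcal T_\infty(Nt)$ converges in law to a Brownian motion $B$ with zero drift and covariance $DI$.*

By Proposition 3.2(i) below, $\mathcal T_\infty$ is also the limit of the backbone on $\mathbb Z^d$ as $z\uparrow z_c$, as in the construction of incipient infinite clusters in [17].

**Theorem 2.2.** *For each $d\ge5$ there exist $\alpha_1,\alpha_2>0$ such that the following holds. Let $z_L\to z_c$, and define $N$ and a random variable $\tau$, independent of $B$, as follows.*

*(i) If $(z_c-z_L)L^{d/2}\to\infty$, let $N=1/(z_c-z_L)$ and let $\tau$ be exponential with rate $\alpha_1$.*

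*(ii) If $(z_L-z_c)L^{d/2}\to s\in\mathbb R$, let $N=L^{d/2}$ and let $\tau$ have density on $(0,\infty)$ proportional to*
$$\int_{\mathbb R}\exp\!\big[\alpha_1s\,(t+y^2)-\alpha_2(t+y^2)^2\big]\,dy. \tag{2.1}$$

*In both cases, as $L\to\infty$,*
$$\Big(\frac{|\mathcal T|}N,\ \Big(\frac{\hat{\mathcal T}(Nt\wedge|\mathcal T|)}{\sqrt N}\Big)_{t\ge0}\Big)\Longrightarrow\big(\tau,\ (B_{t\wedge\tau})_{t\ge0}\big).$$
*All moments of the rescaled length and endpoint also converge.*

Heuristically, $y^2$ in (2.1) is the total length of the long loops of $\mathcal A$. These repel the walk, and they are absent for SAW.

**Corollary 2.3.** *Let $d\ge5$ and $z_L=z_c-a_0L^{-\lambda}$.*

*(i) If $0<\lambda<d/2$ and $a_0>0$, then $|\mathcal T|/\mathbb E|\mathcal T|$ converges to a mean-one exponential variable, $\mathbb E|\mathcal T|\sim L^\lambda/(\alpha_1a_0)$, and $\operatorname{var}|\mathcal T|\sim(\mathbb E|\mathcal T|)^2$.*

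*(ii) If $\lambda>d/2$ and $a_0\in\mathbb R$, then for each integer $k\ge1$*
$$\mathbb E|\mathcal T|^k\sim\frac{k!\,\Gamma(3/2)\,\Gamma(k/2+3/4)}{\Gamma(k+3/2)\,\Gamma(3/4)}\Big(\frac{L^d}{\alpha_2}\Big)^{k/2}.$$
*The standardised length converges in law, and its limit is not the standardised half-normal law.*

*Proof.* Part (i) is immediate. For (ii), integrate $t^k$ against (2.1) with $s=0$, changing variables to $t+y^2$ and $t/(t+y^2)$. In particular,
$$\frac{\mathbb E\tau^2}{(\mathbb E\tau)^2}=\frac9{10}\,\frac{\Gamma(3/4)^2}{\Gamma(5/4)^2}=1.645\ldots,$$
while the half-normal value is $\pi/2$. Both laws have support $[0,\infty)$, so their standardisations have different supports. ∎

Theorem 2.2 also shows that at $z_c$ the mean number of windings along an axis is asymptotic to $\sqrt{2D/\pi}\,\mathbb E(\sqrt\tau)\,L^{d/4-1}$. This exponent was predicted in [11].

## 3. The step operator

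### 3.1. Definitions

We work on $\mathbb T$ or $\mathbb Z^d$. For a set $S$ of deleted edges, $\langle\cdot\rangle_S$ is the Ising expectation with weight $\prod_{e\notin S}(1+z\sigma_e)$, where $\sigma_{xy}=\sigma_x\sigma_y$. On $\mathbb Z^d$ we take the free-boundary limit. A semicolon denotes covariance. Put
$$G_S(x,y)=\langle\sigma_x\sigma_y\rangle_S,\qquad g(S,x)=\sum_yG_S(x,y),\qquad G(x)=G_\emptyset(0,x),\qquad\chi=g(\emptyset,0).$$
A superscript $\infty$ indicates $\mathbb Z^d$ where needed.

The lexicographic order on $\mathbb Z^d$ orders the edges at each vertex in the same way. We call this ordering, and its projection to $\mathbb T$, *homogeneous*. The lexicographic ordering on $\mathbb T$, and its periodic lift to $\mathbb Z^d$, differ from it only on the faces of the fundamental box and their translates. We call these faces the *seam*.

A *state* is a pair $\xi=(S,x)$. Let $e_1,\dots,e_m$ be the edges at $x$ outside $S$, in increasing order, and set
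$$S_i=S\cup\{e_1,\dots,e_i\},\qquad \pi_i=\prod_{j\le i}\big(1+z\langle\sigma_{e_j}\rangle_{S_j}\big)^{-1}.$$
Thus $\pi_i$ is the ratio of the partition functions for $S_i$ and $S$. The step along $e_i=xy$ leads to $\xi'=(S_i,y)$ and has weight $\rho(\xi,\xi')=z\pi_i$. Define
$$q(\xi)=\pi_m\in[4^{-d},1],\qquad W\psi(\xi)=\sum_{\xi'}\rho(\xi,\xi')\psi(\xi').$$
The expansion $\prod_i(1+z\sigma_{e_i})=1+\sum_iz\sigma_{e_i}\prod_{j>i}(1+z\sigma_{e_j})$ shows that, for any ordering,
$$\psi(S,x)=\langle\sigma_xF\rangle_S\quad\text{satisfies}\quad(\psi-W\psi)(\xi)=q(\xi)\langle\sigma_xF\rangle_{S_m}. \tag{3.1}$$
In the last expectation the vertex $x$ is isolated.

For a walk $\gamma$ from $x$, let $\gamma^+$ be its endpoint. Let $\tilde\gamma$ consist of the edges at $\gamma_i$ which precede or equal $\gamma_i\gamma_{i+1}$, for $i<|\gamma|$. The walk leads to the state $\xi\gamma=(S\cup\tilde\gamma,\gamma^+)$. Its weight $\rho_\xi(\gamma)$ is the product of the weights of its steps, and is zero if a step is unavailable. We evaluate functions of states on walks through their final states, and omit $\xi$ when it is $(\emptyset,0)$. Iterating (3.1) with $F=\sigma_y$ gives
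$$\sum_{\gamma:\,\gamma^+=y}\rho_\xi(\gamma)\ll G(y-x). \tag{3.2}$$

Let $\mathcal T^*$ be $\mathcal T$ continued until no untraversed edge of $\mathcal A$ is available. It also ends at $v$. A walk $\gamma$ of positive weight is an initial segment of $\mathcal T^*$ exactly when $\mathcal A\cap\tilde\gamma$ is the edge set of $\gamma$. Hence
$$\mathbb P(\mathcal T^*\text{ begins with }\gamma)=\frac{\rho(\gamma)g(\gamma)}\chi\le\rho(\gamma),\qquad\mathbb P(\mathcal T^*=\gamma)=\frac{\rho(\gamma)q(\gamma)}\chi. \tag{3.3}$$

We use the measure $A_n(\xi,\gamma)=n^{-1}(1-1/n)^{|\gamma|}\rho_\xi(\gamma)$ on walks, and the corresponding operator $A_n=n^{-1}\sum_j(1-1/n)^jW^j$. It satisfies
$$I-A_n=(n-1)A_n(I-W). \tag{3.4}$$

Let $\mathcal X$ be the space of edge sets $S$ of $\mathbb Z^d$ with $\|S\|_0<\infty$, with metric $\|S\triangle S'\|_0$. Finite sets are dense. A subset of $\mathcal X$ is precompact if and only if the contribution to $\|S\|_0$ from outside $\Lambda_r$ tends to zero uniformly as $r\to\infty$. The *environment* of a state $(S,x)$ is $S-x$, which on the torus we identify with a set of edges in the fundamental box. Functions on $\mathcal X$ act on states through their environments.

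### 3.2. Known results

We use the Griffiths, Lebowitz, GHS and Simon–Lieb inequalities, the Gaussian moment bound, the tree diagram bound and the switching lemma; see [1, 8]. In particular, by the first two, lowering the fugacity of an edge $uv$ by $\delta$ lowers $G_S(x,y)$ by at most
$$C\delta\,[G(x-u)G(v-y)+G(x-v)G(u-y)]. \tag{3.5}$$
We also need four results for $z_c/2\le z<z_c$.

**(K1)** $G^\infty(x)\ll U(x)e^{-c\sqrt{z_c-z}\,|x|}$, and this remains true at $z_c$. This is from [7]; see also [13, Section 1.1].

**(K2)** $\chi^\infty\sim c_\chi/(z_c-z)$ as $z\uparrow z_c$, for some $c_\chi>0$ [17].

**(K3)** On the torus, $G(x)\le G^\infty(x)+C\chi^\infty/V$ and
$$0\le\chi^\infty-\chi\ll\frac{(\chi^\infty)^3}V\Big(1+\frac{(\chi^\infty)^2}V\Big).$$
The first bound is [13, Theorem 1.1]. The second follows from Propositions 1.7 and 1.8 and Corollary 2.2 of [13] by summing over the torus. Moreover, at $\beta=\beta_c-c_4L^{-d/2}$ for a suitable $c_4>0$, the kurtosis of the total spin is bounded away from $3$ [13, Theorem 1.4].

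**(K4)** The infrared bound $0\le\hat G^\infty(p)\ll|p|^{-2}$ holds [9]. By [2, Proposition 5.4 and Corollary 5.5], $Z(r)=r^2\hat G^\infty(r,0,\dots,0)$ is non-decreasing on $[0,\pi]$, and for $|p|_1\le\pi/2$
$$|p|_1^{-2}Z(|p|_1)-C\le\hat G^\infty(p)\le|p|_\infty^{-2}Z(|p|_\infty).$$

### 3.3. Auxiliary results

We consider sequences with $N\to\infty$ in three regimes.

- **(L)** The graph is $\mathbb Z^d$, $z=z_c$, and $V=\infty$. The ordering is homogeneous, or is the periodic lift with $L\to\infty$.
- **(H)** The graph is $\mathbb T$, $z=z_c-1/N$, and $N=o(\sqrt V)$.
- **(C)** The graph is $\mathbb T$, $N=\sqrt V$, $|z-z_c|\ll1/N$, and $\chi\ll N$.

By (K2), (K3) and monotonicity, $\chi\sim c_\chi N$ in (H) and $\chi\asymp N$ in (C). We show in Section 5 that the last condition in (C) follows from the others.

Let $\Pi(\gamma)=N^{-1}\rho_{\xi_0}(\gamma)$. On the torus $\xi_0=(\emptyset,0)$. In (L), $\xi_0$ may be any sequence of states with precompact environments.

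**Lemma 3.1.** *In each regime there is $\epsilon_0>0$ such that the following hold uniformly in states $\xi=(S,x)$ and in $2\le n\le\epsilon_0N$, for each of the above orderings.*

*(i) A step on $\mathbb T$ from $\xi$ has at most $e^{C/N}$ times the weight of the same step from $(S+L\mathbb Z^d,x)$ in the critical model on $\mathbb Z^d$ with the lifted ordering.*

*(ii) The $A_n(\xi,\cdot)$-mass of the walks with unwrapped displacement $y\in\mathbb Z^d$ is $O(U_n(y)/n)$.*

*(iii) $G(y)\ll U(y)+N/V$.*

*(iv) On $\mathbb Z^d$, the step weights and $q$ are continuous in $S\in\mathcal X$ and $z\le z_c$. If $x$ is not on the seam, the weights at $\xi$ differ by $o(1)$ from the homogeneous critical weights at its environment.*

*(v) $\sum_\gamma|A_n((S,x),\gamma)-A_n((S\cup e,x),\gamma)|\ll U(e-x)+n/V$.*

*(vi) Let $n\to\infty$. Under $A_n(\xi,\cdot)$, the following are tight: $|\gamma|/n$, the unwrapped increments rescaled diffusively by $n$, and the environment of $(\tilde\gamma,\gamma^+)$, both for $\gamma$ and for its lift. The distance from $\gamma^+$ to the seam diverges in measure. In (L), $\|S\|_{\gamma^+}\to0$ in measure if the environments of $\xi$ are precompact.*

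For fixed $K$, the restriction of $\Pi$ to $\{|\gamma|\le KN\}$ is bounded by a multiple of $A_{\epsilon_0N}(\xi_0,\cdot)$. So (ii) and (vi) also apply to it.

Call a function on the states of $\mathbb Z^d$ with $S\in\mathcal X$ *Lipschitz* if it is bounded and $|\psi(S,x)-\psi(S',x)|\ll\|S\triangle S'\|_x$. It need not be translation invariant.

**Proposition 3.2** (Liouville theorem). *Consider $\mathbb Z^d$ at $z_c$ with the homogeneous ordering.*

*(i) The limit $a=\lim_{z\uparrow z_c}g^\infty/\chi^\infty$ exists. It is Lipschitz and translation invariant, $0\le a\le1$, and $a(\emptyset)=1$. It satisfies $Wa=a$ for every ordering.*

*(ii) Every Lipschitz solution of $W\psi=\psi$ is a constant multiple of $a$.*

*(iii) There is a finite measure $\nu$ on $\mathcal X$, with $\nu(a)=1$, such that $A_n\phi\to\nu(\phi)a$ uniformly on compact sets for every Lipschitz $\phi$ on $\mathcal X$.*

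Set $\kappa=\nu(q)>0$. We mostly use (ii) in the following form. Suppose that $\psi_N(J,y)$, defined for finite edge sets $J$, are uniformly bounded. Suppose that for fixed $J,y,e$ we have $(\psi_N-W\psi_N)(J,y)\to0$ and $\limsup|\psi_N(J,y)-\psi_N(J\cup e,y)|\le CU(e-y)$. Every subsequential limit then extends to a Lipschitz solution of $W\psi=\psi$, so
$$\psi_N(J,y)=a(J,y)\,\psi_N(\emptyset,0)+o(1). \tag{3.6}$$

**Lemma 3.3.** *In any of the three regimes, let $H(\gamma)$ be uniformly bounded, vanish for $|\gamma|>KN$, and change by $o(1)$, uniformly, when a step is appended. Then for bounded continuous $\phi$ on $\mathcal X$,*
$$\Pi[H\phi]=\nu(\phi)\,\Pi[Ha]+o(1).$$

Call a sequence of torus states *sparse* if $|S|\ll N$ and the environments are precompact. In (C), define
$$Y=V^{-3/4}\sum_x\sigma_x,\qquad m_j(S)=\langle Y^{2j}\rangle_S,\qquad\psi_j(S,x)=V^{1/4}\langle\sigma_xY^{2j-1}\rangle_S .$$
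Note that $\psi_1=g/N$. In (H), define only $\psi_1=g/N$, $m_0=1$ and $m_1=c_\chi$.

**Proposition 3.4.** *Let $j\ge1$ in (C), or $j=1$ in (H).*

*(i) Uniformly over states, $\psi_j$ is bounded, $m_j\le(Cj)^j$, $0\le m_j(S)-m_j(S\cup e)\ll1/N$, and*
$$N(\psi_j-W\psi_j)=(2j-1)\,q\,m_{j-1}+o(1).$$

*(ii) Along sparse sequences, $\psi_j=a\,m_j+o(1)$.*

*(iii) For each edge $e$ at the origin there is a continuous $b_e:\mathcal X\to[0,1]$, depending only on $d$ and $e$, such that along sparse sequences in (C)*
$$N\langle\sigma_{x+e};Y^{2j}\rangle_S=b_e(S,x)\,(m_{j+1}-m_1m_j)+o(1).$$

By Lemma 3.1(vi), the errors in (ii) and (iii) tend to zero in $\Pi$-measure on $\{|\gamma|\le KN\}$.

Finally, let $\theta$ be smooth with compact support in $(u,\infty)$, and evaluate it at $|\gamma|/N$. Let $\Xi$ be a bounded function of the first $\lceil uN\rceil$ steps. Summation by parts gives, for bounded $\psi$,
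$$\Pi[\Xi\,\theta\,N(\psi-W\psi)]=\Pi[\Xi\,\theta'\psi]+O(1/N). \tag{3.7}$$

## 4. Proof of Theorem 2.1

If $a(\xi)>0$, let $Q_\xi$ be the law of the Markov chain started at $\xi$ with transition probabilities $\rho(\xi,\xi')a(\xi')/a(\xi)$. We define $\mathcal T_\infty$ to be the walk under $Q_{(\emptyset,0)}$, with the homogeneous ordering.

Part (i) follows, along subsequences, from (3.3), Lemma 3.1(iv), Proposition 3.4 and Lemma 5.1 below. It is not used elsewhere. Part (ii) is a special case of the next result.

**Proposition 4.1.** *In regime (L), suppose that $a(\xi_0)$ is bounded away from zero. Under $Q_{\xi_0}$, the increments of the walk, rescaled diffusively by $N$, converge in law to $B$.*

*Proof.* Translate the starting point to $0$. Since
$$\Pi[aF]=\frac{a(\xi_0)}N\sum_{i\ge0}Q_{\xi_0}[F(\text{first }i\text{ steps})], \tag{4.1}$$
Lemma 3.1(vi) gives tightness. Let $X$ be a subsequential limit. It is continuous.

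Letting $z\uparrow z_c$ and using Helly's theorem, we see that $\hat G^\infty$ at $z_c$ is a function satisfying the bounds in (K4) almost everywhere, with some bounded non-decreasing $Z$. Along a further subsequence, $N^{-1}\hat G^\infty(p/\sqrt N)$ converges weakly, away from the origin, to a function $\mathcal G$. This function has the symmetries of the lattice, and
$$Z(0+)\,|p|_1^{-2}\le\mathcal G(p)\le Z(0+)\,|p|_\infty^{-2}. \tag{4.2}$$

Let $f(x)=\int\hat f(p)e^{ip\cdot x}dp$ with $\hat f\in C_c^\infty(\mathbb R^d\setminus0)$, and put
$$\psi(S,x)=N^{-1}\sum_yG_S(x,y)f(y/\sqrt N).$$
These functions are uniformly Lipschitz by (K1) and (3.5). By (3.1), $N(\psi-W\psi)=qf(x/\sqrt N)$ for every ordering. Applying (3.6) to arbitrary translates of $\psi$ gives $\psi(S,x)=a(S,x)\psi(\emptyset,x)+o(1)$, uniformly for environments in a compact set. Moreover
$$\psi(\emptyset,x)=\int\hat f(p)\,\mathcal G(p)\,e^{ip\cdot x/\sqrt N}dp+o(1)$$
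for $|x|\ll\sqrt N$.

Insert $\psi$ in (3.7), with $\Xi$ a bounded continuous function of the rescaled path up to time $u$. Apply Lemma 3.3 with $\phi=q$ on the left, and then (4.1). As $\hat f$ is arbitrary, we find for almost every $p$ that
$$\kappa\int\theta(t)\,\mathbb E[\Xi e^{ip\cdot X_t}]\,dt=\mathcal G(p)\int\theta'(t)\,\mathbb E[\Xi e^{ip\cdot X_t}]\,dt .$$
Countably many choices of $u,\Xi,\theta$ suffice, so the exceptional set of $p$ can be taken independent of them. It follows that $\mathcal G(p)>0$ and
$$\mathbb E\big[e^{ip\cdot(X_t-X_u)}\,\big|\,X_{[0,u]}\big]=e^{-\kappa(t-u)/\mathcal G(p)} .$$
Thus $X$ is a continuous Lévy process with the symmetries of the lattice. It is therefore a driftless Brownian motion with covariance $DI$, where $\mathcal G(p)=2\kappa/(D|p|^2)$ and $0<D<\infty$. Letting $p$ approach a coordinate axis in (4.2) gives $D=2\kappa/Z(0+)$, which does not depend on the subsequence. ∎

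## 5. Proof of Theorem 2.2

We first record some consequences of (3.2), (3.3) and Lemma 3.1 in regimes (H) and (C). The law of $\mathcal T^*$ is comparable to $\Pi$. Splitting a walk at $k$ marked times gives
$$\sum_\gamma\rho(\gamma)\binom{|\gamma|+k}k\le(CN)^{k+1},$$
so $|\mathcal T^*|/N$ has a uniformly exponential tail. The same holds for the rescaled unwrapped endpoint. Indeed, by Lemma 3.1(ii), the probability that it exceeds $r$ while $|\mathcal T^*|\le\delta rN$ is $O(e^{C\delta r-cr})$. Also $\mathbb P(|\mathcal T^*|\le\delta N)\ll\delta$.

Splitting at the first visit to $v$ and at one later time gives
$$\mathbb E(|\mathcal T^*|-|\mathcal T|)\ll\sum_yG(y)^2\ll1.$$
The rescaled length and path are tight by Lemma 3.1(vi). It therefore suffices to identify their subsequential limits $(\tau,X)$ for $\mathcal T^*$. We use two lemmas, whose proofs follow that of the theorem.

**Lemma 5.1.** *Under the hypotheses of Theorem 2.2, $\chi\asymp N$. In any subsequential limit, $\tau$ has the stated law. If $\Xi$ is a bounded function of $X_{[0,u]}$, then $\mathbb E(\Xi\mid\tau>t)$ is independent of $t\ge u$.*

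Given integers $i_0<\dots<i_m$, let $P_k$ be the conditional law, given the first $i_k$ steps of $\mathcal T^*$, of the next $i_{k+1}-i_k$ steps. Its total mass is the conditional probability of surviving to time $i_{k+1}$.

**Lemma 5.2.** *In (H) or (C), let $0=t_0<\dots<t_m\le K$. There are integers $i_k=t_kN+o(N)$, and probability laws $Q_k$ determined by the first $i_k$ steps, such that the rescaled $Q_k$ converge in probability to the law of $B$ on $[0,t_{k+1}-t_k]$, and*
$$\limsup_{L\to\infty}\sum_{k<m}\mathbb E\big(\|P_k-Q_k\|_1\,;\,|\mathcal T^*|\ge i_k\big)\le C.$$
*The constant depends on $K$ but not on the partition.*

*Proof of Theorem 2.2.* Fix $t>0$, a step function $p:[0,t]\to\mathbb R^d$ and a small $\delta>0$. Take a partition of $[0,t]$ of mesh at most $\delta$, with $p$ equal to $p_k$ on its $k$th interval. Let $\omega$ be continuous with $\mathbf 1(|x|\le\delta)\le\omega(x)\le\mathbf 1(|x|\le2\delta)$. With $\Delta_k=X_{t_{k+1}}-X_{t_k}$, put
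$$f_k=\omega(\Delta_k)\Big[e^{ip_k\cdot\Delta_k+D|p_k|^2(t_{k+1}-t_k)/2}-1\Big],\qquad M_k=\prod_{l<k}(1+f_l).$$
Then $|f_k|\ll\delta$ and $|M_k|\ll1$, uniformly in the partition. Let $\mathbb E^B$ denote expectation with $X$ replaced by $B$. Lemmas 5.1 and 5.2, in that order, give
$$|\mathbb E(M_m-1;\tau>t)|\le\sum_k|\mathbb E(M_kf_k;\tau>t_{k+1})|\ll\delta+\sum_k|\mathbb E^Bf_k| .$$
Without the cutoff $\omega$, each $f_k$ has Brownian mean zero. Gaussian tails therefore make the last sum vanish as the mesh tends to zero. By continuity of $X$, the probability that the cutoff affects $M_m$ also vanishes. Letting $\delta\to0$ afterwards, we find that $X_{[0,t]}$, conditioned on $\tau>t$, has the law of $B_{[0,t]}$.

This holds for every $t$. Hence, for almost every value of $\tau$, the conditional law of $X_{[0,u]}$ is Brownian for all rational $u<\tau$. Since $X$ is continuous and is constant after $\tau$, the theorem follows. ∎

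*Proof of Lemma 5.1.* We shall twice meet the system
$$m_j'=c\,(m_{j+1}-m_1m_j),\qquad m_0=1,\qquad0\le m_j\le(Cj)^j, \tag{5.1}$$
with $c\in\mathbb R$. Its solutions are determined by their initial values. Indeed, $u_j=m_j\exp(c\int m_1)$ satisfies $u_j'=cu_{j+1}$, so the bounds make $u_j$ real analytic. The even moments of the probability laws proportional to $e^{cty^2}\mu(dy)$ satisfy the differential equations in (5.1).

*Step 1: deleting the walk tilts the law of $Y$.* Work in (C). Pass to a subsequence along which $Y$, under $\langle\cdot\rangle_\emptyset$, converges with all its moments to a law $\mu$. Write $\Delta_j=m_{j+1}-m_1m_j$. For $e\notin S$,
$$m_j(S)-m_j(S\cup e)=\frac{z\langle\sigma_e;Y^{2j}\rangle_{S\cup e}}{1+z\langle\sigma_e\rangle_{S\cup e}} .$$
By Proposition 3.4(iii), a step $\xi\to\xi'$ from a sparse state off the seam thus lowers $m_j$ by $N^{-1}[b(\xi,\xi')\Delta_j+o(1)]$. For each direction of step, $b\ge0$ is a bounded continuous function of the environment, and does not depend on $j$. Define
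$$\bar b=\nu\Big(\sum_{\xi'}\rho(\xi,\xi')a(\xi')b(\xi,\xi')\Big),\qquad\mathcal D(\gamma)=m_j(\gamma)-m_j(\emptyset)+\frac{\bar b}N\sum_{i<|\gamma|}\Delta_j(\gamma_{[0,i]}).$$
The function $\phi=\sum_{\xi'}\rho(\xi,\xi')a(\xi')(\bar b-b(\xi,\xi'))$ has $\nu(\phi)=0$.

Let $\theta\ge0$ be smooth and non-increasing on $[0,\infty)$, with compact support. Sum the increments of $\theta\mathcal D^2$ along $\mathcal T^*$. The increments of $\mathcal D$ are $O(1/N)$, so (3.3) and Proposition 3.4(ii) give
$$\mathbb E\big[\theta\,\mathcal D(\mathcal T^*)^2\big]\le\frac{2N}\chi\,\Pi[\theta\,\mathcal D\,m_1\Delta_j\,\phi]+o(1).$$
The right side tends to zero by Lemma 3.3. Thus $\mathcal D\to0$ in $\Pi$-measure. By (3.3) and the bound on its increments, $\mathcal D\to0$ uniformly along $\mathcal T^*$, in probability.

The functions $t\mapsto m_j(\mathcal T^*_{[0,tN]})$ are asymptotically Lipschitz, so all their limits solve (5.1) with $c=-\bar b$. Consequently $m_j(\gamma)-m_j(|\gamma|/N)\to0$ in $\Pi$-measure, where $m_j(t)$ is the $2j$th moment of
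$$\mu_t(dy)\propto e^{-\bar bty^2}\mu(dy).$$

*Step 2: the length.* Work in (H) or (C). Insert $\psi_j$ in (3.7) and use Proposition 3.4. Lemma 3.3 lets us replace $a$ by $q/\kappa$, and then (3.3) gives
$$\kappa(2j-1)\,\mathbb E[\Xi\,\theta(\tau)\,m_{j-1}(\tau)]=\mathbb E[\Xi\,\theta'(\tau)\,m_j(\tau)] . \tag{5.2}$$
For $j=1$, this says that the measure $p(dt)=\mathbb E(\Xi;\tau\in dt)$ solves
$$(m_1p)'=-\kappa p \tag{5.3}$$
on $(u,\infty)$. Since $m_1$ is smooth and positive, all solutions are multiples of one smooth positive function. This proves the last assertion of the lemma. From now on $\Xi=1$ and $u=0$. As $\tau$ has no atom at $0$, $p$ is its density. In (H) it is exponential with rate $\alpha_1=\kappa/c_\chi$.

In (C), (5.2) gives $(m_jp)'=-\kappa(2j-1)m_{j-1}p$. Since also $m_j'=-\bar b\Delta_j$, at $t=0$ we obtain
$$(\bar b/\kappa)\,m_{j+1}-r\,m_j=(2j-1)\,m_{j-1},\qquad j\ge1,$$
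for a constant $r$ independent of $j$. By symmetry of $\mu$, it follows that $\int(\bar by^3/\kappa-ry)F\,d\mu=\int F'd\mu$ for every polynomial $F$. The Gaussian moment bound extends this to $F(y)=e^{iky}$. Hence
$$\mu(dy)\propto f(y^2)\,dy,\qquad f(u)=\exp\Big(\frac{ru}2-\frac{\bar bu^2}{4\kappa}\Big). \tag{5.4}$$
It follows that $\mu_t(dy)\propto f(y^2+2\kappa t)\,dy$. An integration by parts in $y$ now shows that (5.3) is solved by
$$p(t)\propto\int_{\mathbb R}f(y^2+2\kappa t)\,dy . \tag{5.5}$$
The constant $\bar b$ depends only on $d$. It is positive, since otherwise (5.4) would be Gaussian at the point specified in (K3), which lies in regime (C).

*Step 3: crossing the window.* Let $z=z_c+s/N$ with $N=\sqrt V$, and now regard $m_j(\emptyset)$ as a function of $s$. By (K2) and (K3), each fixed $s<0$ is in regime (C). Proposition 3.4(iii) gives
$$\partial_sm_j=\frac{dN}{1-z^2}\langle\sigma_e;Y^{2j}\rangle_\emptyset=b_0\Delta_j+o(1),\qquad b_0=\frac{d\,b_e(\emptyset)}{1-z_c^2},$$
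uniformly as long as $|s|$ and $m_1=\chi/N$ are at most any fixed $K$.

Take a subsequence along which $Y$ converges at $s=-1$. By uniqueness for (5.1), as long as $m_1\le K$ the limit at $s$ is (5.4) with $r=2b_0s+r_0$, for some constant $r_0$. Since $\bar b>0$, the variances of these laws are bounded on any compact interval of $s$. Choose $K$ larger than that bound. By continuity in $s$, $m_1$ cannot reach $K$ on the interval when $L$ is large. Thus $\chi\ll N$ throughout the window, and the convergence is locally uniform in $s$.

As $s\to-\infty$, (K2) and (K3) show that the limiting value of $1/m_1$ is $|s|/c_\chi+O(1/|s|)$. For the law (5.4), it is $|r|+O(1/|r|)$ as $r\to-\infty$. Therefore $r=s/c_\chi$ along every subsequence. Rescaling $y$ in (5.5) gives (2.1), with $\alpha_2=\kappa\bar b$. ∎

*Proof of Lemma 5.2.* Let $\xi_i$ be the state after $i$ steps of $\mathcal T^*$. Let $\hat\xi_i=(\hat S_i,\hat x_i)$ be the state of the unwrapped walk on $\mathbb Z^d$ with the lifted ordering. All statements about time $i$ are on the event $|\mathcal T^*|\ge i$.

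The deleted edges on the torus lift to $\hat S_i+L\mathbb Z^d$. By Lemma 3.1(i) and (3.5),
$$\rho(\xi_i,\xi_{i+1})\le e^{\delta_i}\rho^\infty(\hat\xi_i,\hat\xi_{i+1}),\qquad\delta_i=\frac CN+C\sum_{l\le i}\sum_{u\ne0}U(\hat x_i-\hat x_l+Lu)^2,$$
where $\rho^\infty$ is the critical weight. Splitting at $l$, and using (3.3) and Lemma 3.1(ii),
$$\mathbb E\sum_{i\le2KN}\delta_i\ll1+N\sum_{u\ne0}(U_N*U^2)(Lu)\ll1+\frac{N^2}V\ll1 . \tag{5.6}$$
Here we used $(U_N*U^2)(y)\ll U_{4N}(y)+NU(y)^2$.

Let $i$ be uniform in $[0,2KN]$. The environments of $\xi_i$ and $\hat\xi_i$ are tight. By (5.6), they agree in any fixed box with probability tending to one, so $a(\xi_i)-a(\hat\xi_i)\to0$. By (3.3), $\mathbb P(g(\xi_i)\le\delta N)\ll\delta$. Propositions 3.4(ii) and 4.1 therefore show that, in probability,
$$\frac{g(\xi_i)}{N\,a(\hat\xi_i)\,m_1(\xi_i)}\to1,$$
and that the rescaled law $Q_{\hat\xi_i}$ tends to the law of $B$. By Markov's inequality, both statements hold along suitable deterministic times $i_k=t_kN+o(N)$.

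Let $Q_k$ be the law of the first $i_{k+1}-i_k$ steps under $Q_{\hat\xi_{i_k}}$, defined arbitrarily if $a(\hat\xi_{i_k})=0$. Since $m_1$ is non-increasing along the walk, the likelihood ratio of the steps actually taken satisfies
$$\log\frac{P_k}{Q_k}\le\sum_{i_k\le i<i_{k+1}}\delta_i+o(1)$$
in probability. Finally,
$$\|P_k-Q_k\|_1\le2P_k\big[1\wedge\log_+(P_k/Q_k)\big]+\big(1-P_k[1]\big).$$
The expectations of the last term sum to at most one, since the walk stops only once. The result follows from (5.6). ∎

## 6. Proof of Proposition 3.2 and Lemma 3.3

For a unit vector $u$, let $R_u\in\mathcal X$ be the set $\tilde\gamma$ of the straight walk $(\dots,-2u,-u,0)$. The following irreducibility statement is proved at the end of this section.

**Lemma 6.1.** *Let $S\in\mathcal X$ satisfy $\limsup_nA_n1(S,0)>0$. For every $u$ and $\delta>0$, there is a walk $\gamma$ with $\rho_{(S,0)}(\gamma)>0$ whose final environment is within $\delta$ of $R_u$.*

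*Proof of Proposition 3.2.* If $\psi$ is Lipschitz, then the functions $A_n\psi$ are uniformly Lipschitz. Indeed, by Lemma 3.1(ii) and (v),
$$|A_n\psi(S,x)-A_n\psi(S\cup e,x)|\ll U(e-x)+n^{-1}(U_n*U)(e-x)\ll U(e-x).$$
By Arzelà–Ascoli and (3.4), every subsequence of $A_n\psi$ has a further subsequence converging, uniformly on compact sets, to a Lipschitz fixed point of $W$.

Let $\bar a$ be such a limit of $A_n1$. It is translation invariant. Any bounded fixed point $\psi$ equals $A_n\psi$, so $|\psi|\le\|\psi\|_\infty\bar a$.

By (3.5), the functions $g^\infty/\chi^\infty$ are also uniformly Lipschitz. Let $a$ be a subsequential limit as $z\uparrow z_c$. By (3.1) and Lemma 3.1(iv), it has all the properties listed in (i). Griffiths' inequality gives $a(R_u,0)\ge z_c^k\,a(R_u,ku)$. As $k\to\infty$, $\|R_u\|_{ku}\to0$, and so $a(R_u,ku)\to1$. Hence
$$\bar a(R_u)\ge a(R_u)>0. \tag{6.1}$$

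Now let $\psi$ be a Lipschitz fixed point. Consider the Markov chain $\xi_j=(S_j,x_j)$ with transition probabilities $\rho(\xi,\xi')\bar a(\xi')/\bar a(\xi)$, started at any state with $\bar a>0$. With $\phi=\psi/\bar a$, the process $\phi(\xi_j)$ is a bounded martingale. Let $\phi_\infty$ be its limit.

By Lemma 3.1(vi), the environments at independent geometric times of diverging mean are tight. The probability that $\bar a\le\delta$ at such a time is $O(\delta)$. It follows that, almost surely, the environments of $\xi_j$ converge along a random subsequence to some $S_\infty$ with $\bar a(S_\infty)>0$.

For each $k$, we have $\sum_j\mathbb E|\phi(\xi_{j+k})-\phi(\xi_j)|^2<\infty$. The corresponding conditional expectations given $\xi_j$ thus tend to zero almost surely. Along the subsequence, therefore,
$$\phi(\xi_j\gamma)\to\phi_\infty \tag{6.2}$$
for every finite sequence of steps $\gamma$ having positive probability from $(S_\infty,0)$.

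Take $\gamma$ from Lemma 6.1 applied to $S_\infty$, with $\delta$ small, and let $w$ be its endpoint. By (6.1), both $\gamma$ and $\gamma$ followed by the step $u$ have positive probability. Both end in environments within $O(\delta)$ of $R_u$. Put $f(x)=\phi(R_u+x,x)$, and let $\phi^u(S,x)=\phi(S+u,x+u)$ be the ratio corresponding to a translate of $\psi$. Apply (6.2) to $\phi$ with the longer walk, and to $\phi^u$ with the shorter. For large $j$ in the subsequence,
$$\phi_\infty=f(x_j+w+u)+O(\delta)=\phi^u_\infty+O(\delta). \tag{6.3}$$
So $\phi_\infty=\phi_\infty^u$ almost surely, and taking expectations gives $\phi=\phi^u$. This holds for every $u$, so $f$ is constant. Now (6.3) shows that $\phi_\infty$, and hence $\phi$, equals this constant, whatever the starting state.

Every Lipschitz fixed point is thus a multiple of $\bar a$. This includes $a$, which is non-zero, so (ii) follows. The normalisation $a(\emptyset)=1$ determines $a$, which proves (i).

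For (iii), suppose that $A_m\phi\to ca$ and $A_n\phi\to c'a$ along two subsequences. By (3.4), $A_nA_m\phi-A_n\phi=O(m/n)$. By tightness, $A_n(A_m\phi-ca)(\emptyset)\to0$ as $m\to\infty$, uniformly in $n$. Hence $c=c'$. The tight distributions of the environment under $A_n((\emptyset,0),\cdot)$ therefore converge weakly, and their limit is the required $\nu$. ∎

*Proof of Lemma 3.3.* By tightness we may assume that $\phi$ is Lipschitz. Let $W$ and $A_m$ be the homogeneous critical operators on $\mathcal X$, and fix $j$. By Lemma 3.1(iv) and (vi),
$$\Pi[H\,W^j\phi]=\sum_\gamma\sum_{|\gamma'|=j}\Pi(\gamma\gamma')H(\gamma)\phi(\gamma\gamma')+o(1)=\Pi[H\phi]+o(1).$$
The second equality holds because $H(\gamma)=H(\gamma\gamma')+o(1)$, and walks with fewer than $j$ steps have mass $O(1/N)$. Since $\|W^j\|\ll j+1$ by Lemma 3.1(ii), we may sum over $j$ to get $\Pi[H\phi]=\Pi[HA_m\phi]+o(1)$ for fixed $m$. Now let $m\to\infty$, using Proposition 3.2(iii) and tightness. ∎

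*Proof of Lemma 6.1.* Let $r=\lceil K\sqrt n\rceil$. By Lemma 3.1(vi), for some $K$ and arbitrarily large $n$, the walks of length at most $Kn$ which stay in $\Lambda_r$ have $A_n((S,0),\cdot)$-mass bounded away from zero. By Lemma 3.1(ii), any $m$ endpoints carry mass $O(m^{2/d}/n)$. These walks therefore have at least $cr^d$ distinct endpoints.

The set $S$ has $O(r^{d-2})$ edges in $\Lambda_{4r}$. So the segment from $y$ to $y+3ru$ avoids $S$ for all but $O(r^{d-1})$ points $y\in\Lambda_r$. The average of $\|S\|_{y+3ru}$ over $y\in\Lambda_r$ is
$$O\Big(\sum_{e\in S}U(e)\wedge r^{2-d}\Big)=o(1).$$
Hence one of our walks ends at a point $y$ for which the segment avoids $S$ and $\|S\|_{y+3ru}=o(1)$.

Append the segment and erase loops. The resulting walk $\gamma$ is self-avoiding and avoids $S$. It has positive weight, since each step deletes only edges at the vertex being left. Its last $r-1$ steps are straight, and its other $O(n)$ vertices are at distance at least $r-1$ from its endpoint. Its final environment is thus within $o(1)+O(nr^{2-d})=o(1)$ of $R_u$. ∎

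## 7. Proof of Proposition 3.4

The spin identities in (ii) and (iii) do not involve the ordering, so we use the homogeneous one to prove them.

In (H), part (i) follows from (3.1). By (3.5), deleting $e$ changes $g(S,x)/N$ by $O(U(e-x)+N/V)$. Since $|S|N/V\to0$, we may truncate $S$ to a large fixed box and apply (3.6), which gives (ii). From now on we work in (C).

### 7.1. A single spin

Fix $k>0$, and let $\langle\cdot\rangle_{S,h}$ be the expectation in the field $h=kV^{-3/4}$. Put
$$\zeta_S=\langle e^{kY}\rangle_S,\qquad\psi(S,x)=V^{1/4}\langle\sigma_xe^{kY}\rangle_S=V^{1/4}\zeta_S\langle\sigma_x\rangle_{S,h}.$$
By Griffiths' inequalities, the Taylor coefficients in $k$ of both functions are non-negative and decreasing in $S$. The Gaussian bound $m_j(\emptyset)\le(2j-1)!!\,(\chi/N)^j$ shows that both functions are bounded. In particular $\langle\sigma_x\rangle_{S,h}\ll V^{-1/4}$.

The GHS inequality gives $\langle\sigma_x;\sigma_u\rangle_{S,h}\le G(x-u)$ and, in the same measure,
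$$\langle\sigma_x;\sigma_u\sigma_v\rangle\le\langle\sigma_x;\sigma_u\rangle\langle\sigma_v\rangle+\langle\sigma_x;\sigma_v\rangle\langle\sigma_u\rangle .$$
So deleting $e$ changes $V^{1/4}\langle\sigma_x\rangle_{S,h}$ by $O(U(e-x)+1/N)$. Averaging over $x$, and then integrating in $k$, shows that it changes $\langle Y\rangle_{S,h}$ and $\zeta_S$ by $O(1/N)$. With (3.1), we obtain
$$|\psi(S,x)-\psi(S\cup e,x)|\ll U(e-x)+1/N,\qquad N(\psi-W\psi)=k\,q\,\zeta_S+o(1). \tag{7.1}$$

We shall show that along sparse sequences
$$\psi(S,x)=a(S,x)\langle Ye^{kY}\rangle_S+o(1). \tag{7.2}$$
All the functions involved are entire and locally bounded in $k$. By Vitali's theorem we may differentiate these relations in $k$, so (i) and (ii) follow.

Suppose that $\|S\|_y\to0$, that $|S'|=o(N)$, and that the environments of $(S',y)$ are precompact. Apply (3.6) to $(J,v)\mapsto\psi(S\cup(J+y),v+y)$, and truncate $S'$ using (7.1). For each unit vector $u$, this gives
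$$\psi(S\cup S',y)=a(S',y)\psi(S,y)+o(1),\qquad\psi(S,y+u)=\psi(S,y)+o(1). \tag{7.3}$$
By separating the edges within distance $\log L$ of $x$, it therefore suffices to prove (7.2) when $\|S\|_x\to0$.

Let $f(y)=\psi(S,y)$. Its average over $\mathbb T$ is $\bar f=\langle Ye^{kY}\rangle_S$. The average of $\|S\|_y$ is $O(NL^2/V)=o(1)$. Choose $n$ with $L^2=o(n)$ and $n=o(N)$. By Lemma 3.1(ii), the endpoint distribution of $A_n$ is at most $C/V$, apart from a part of mass $O(L^2/n)=o(1)$. Hence $\|S\|_{\gamma^+}\to0$ in measure, and (7.3) applies with $S'=\tilde\gamma$.

By (3.4) and (7.1), $\psi=A_n\psi+O(n/N)$. Using (7.3) and then Lemma 3.1(v), we find that whenever $\|S\|_y\to0$,
$$f(y)=\sum_\gamma A_n((S,y),\gamma)\,a(\tilde\gamma,\gamma^+)f(\gamma^+)+o(1)=\sum_w\mathsf K(w)f(y+w)+o(1), \tag{7.4}$$
where $\mathsf K(w)=\sum_{\gamma^+=w}A_n((\emptyset,0),\gamma)\,a(\gamma)$. When $S=\emptyset$, $f$ is a constant bounded away from zero, so $\sum_w\mathsf K(w)\to1$.

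Relations (7.3) and (7.4) hold for all but $o(V)$ sites $y$. In terms of the normalised Fourier coefficients of $f$, Parseval's identity gives
$$\sum_p|\hat f(p)|^2\big(|p|^2+|1-\hat{\mathsf K}(p)|^2\big)\to0 .$$
If $0<|p|\le\delta$, then for uniform $w$ the angle $p\cdot w$ is uniform on a subgroup of the circle with spacing at most $\delta$. It lies within $\delta$ of $0$ with probability at most $\delta$. The bound on the endpoint distribution then gives
$$1-\operatorname{Re}\hat{\mathsf K}(p)\ge(1-\cos\delta)(1-C\delta)-o(1).$$
Fixing $\delta$ small, we conclude that $f-\bar f\to0$ in mean square. Now (7.4) at $y=x$ gives $f(x)=\bar f+o(1)$, which is (7.2). ∎

### 7.2. A pair of neighbouring spins

Translate the state to the origin, and suppose that its environments converge to $S_\infty$. Let $e=xy$ be an edge at the origin. We show that
$$N\langle\sigma_e;Y\rangle_{S,h}=b_e(S_\infty)\langle Y^2;Y\rangle_{S,h}+o(1), \tag{7.5}$$
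where $b_e(S_\infty)\in[0,1]$ depends on neither $k$ nor the sequence.

*Step 1: random currents.* Join each vertex to a ghost vertex $\mathfrak g$ by an edge of fugacity $\tanh h$. Let $\mu_S^A$ give each edge set $\eta$, avoiding $S$ and with $\partial\eta=A$, the weight $\prod_{e'\in\eta}z_{e'}$ divided by the partition function. Its mass is $\langle\sigma_A\rangle_{S,h}$, with $\sigma_{\mathfrak g}=1$. Sources are listed modulo 2.

Let $\mu_S^{A,A'}$ be the product of $\mu_S^A(\eta_1)$, $\mu_S^{A'}(\eta_2)$, and Bernoulli percolation $\eta_3$ with parameters $z_{e'}^2$ off $S$. The union $\eta_1\cup\eta_2\cup\eta_3$ is the trace of a double random current, and connections refer to this union. For functions $F$ of the union, the switching lemma reads
$$\mu_S^{A,\emptyset}[F\,\mathbf 1(u\leftrightarrow v)]=\mu_S^{A\triangle uv,\,uv}[F].$$
Given a cluster, the configuration off it is a double current on the remaining graph.

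Let $\mathcal C$ be the cluster of $y$, and $\bar{\mathcal C}$ the set of lattice edges touching it. Switching gives $\langle\sigma_x\sigma_y;\sigma_w\rangle_{S,h}=\mu_S^{xyw\mathfrak g,\emptyset}[x\nleftrightarrow y]$. Conditioning on the cluster of $w$, we obtain for arbitrary $x,y,w$
$$\langle\sigma_x\sigma_y;\sigma_w\rangle_{S,h}=\Psi(x;y,w)+\Psi(y;x,w), \tag{7.6}$$
where
$$\Psi(x;y,w)=\mu_S^{yw,\emptyset}\big[\mathbf 1(x,\mathfrak g\notin\mathcal C)\langle\sigma_x\rangle_{S\cup\bar{\mathcal C},h}\big]$$
is symmetric in $y$ and $w$.

Put $\mathbf n=N^{-1}\sum_w\mu_S^{yw,\emptyset}$ and $\Phi(\mathcal C)=\mathbf 1(\mathfrak g\notin\mathcal C)\langle Y\rangle_{S\cup\bar{\mathcal C},h}$. By Section 7.1, $\langle\sigma_u\sigma_v\rangle_{S,h}\ll U(u-v)+1/N$. So $\mathbf n$ has bounded mass, and switching gives
$$\mathbf n(u\in\mathcal C)\ll U(u-y)+1/N . \tag{7.7}$$
Thus $|\mathcal C|/N$ and the environment of $(S\cup\bar{\mathcal C},x)$ are tight under $\mathbf n$. By (7.2) and (7.6),
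$$N\langle\sigma_e;Y\rangle_{S,h}=I(x,y)+I(y,x)+o(1),\qquad I(x,y)=\mathbf n\big[a(S\cup\bar{\mathcal C},x)\,\Phi(\mathcal C)\big]. \tag{7.8}$$
Next, sum (7.6) over its first two arguments, with the third equal to $y$. Using (7.2) and its second derivative in $k$, we get
$$2\,\mathbf n[\Phi]=V^{1/4}\langle Y^2;\sigma_y\rangle_{S,h}+o(1)=a(S_\infty,y)\langle Y^2;Y\rangle_{S,h}+o(1). \tag{7.9}$$
It remains to decouple the two factors in $I(x,y)$.

*Step 2: the first factor is nearly local.* Let $\mathcal C_t$ be the cluster of $y$ using only lattice edges in $\Lambda_t$. By switching, $\mathbf n(u\in\mathcal C\setminus\mathcal C_t)$ is at most a constant times the $\mu_S^{uy}$-mass of the sets containing no path from $y$ to $u$ in $\Lambda_t$. For such a set, the walk from $y$ either leaves $\Lambda_t$ or stops at a vertex whose ghost edge is present. For fixed $t$ the second case has mass $o(1)$. For fixed $u$ and large $t$, (3.2) bounds the first by
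$$C\sum_{v\in\partial\Lambda_t}U(v-y)U(v-u)+o(1)\ll t^{3-d}+o(1).$$
Together with (7.7), this lets us replace $a(S\cup\bar{\mathcal C},x)$ by the local function $F_t=a(S_\infty\cup\bar{\mathcal C}_t,x)$. The error vanishes as $L\to\infty$ and then $t\to\infty$.

*Step 3: the second factor ignores nearby edges.* Let $\Lambda=\Lambda_{\log L}$, and let $\mathcal C^+$ be the union of the clusters meeting $\Lambda$. Then $\Phi^+=\Phi(\mathcal C^+)$ does not depend on the lattice edges inside $\Lambda$. If $\mathfrak g\in\mathcal C$, both $\Phi$ and $\Phi^+$ vanish. Otherwise, condition on $\mathcal C$. The rest is sourceless, so its connection probabilities are squares of correlations. Hence $\mathfrak g\in\mathcal C^+$ with probability $O(|\Lambda|/N)$, and the mean of $|\mathcal C^+\setminus\mathcal C|$ is $O(|\Lambda|)$. Each deleted edge changes $\langle Y\rangle_{S,h}$ by $O(1/N)$, so $\mathbf n|\Phi-\Phi^+|\to0$.

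*Step 4: exchanging clusters.* Let $\Lambda'=\Lambda_{\log\log L}$. Let $F(\eta)$ be bounded and depend on a set $J$ of lattice edges in $\Lambda'$. Let $F'(\eta)$ be bounded and independent of the lattice edges in $\Lambda$. For any $S'$ and $A$,
$$\big|\mu_{S'}^A[FF']-\mu_{S'}^\emptyset[F]\,\mu_{S'}^A[F']\big|\ll\mu_{S'}^{A,\emptyset}\big[J\leftrightarrow A\cup\Lambda^c\cup\{\mathfrak g\}\big]. \tag{7.10}$$
Indeed, off the event on the right, exchange $\eta_1$ and $\eta_2$ on the clusters of the endpoints of $J$. This is a weight-preserving involution which turns $F(\eta_1)F'(\eta_1)$ into $F(\eta_2)F'(\eta_1)$.

For $A=\emptyset$, switching bounds the right side by $C|J|(\log L)^{3-d}$. For $A=vw$, first separate the event $J\leftrightarrow v$, and on its complement condition on the cluster of $v$. Writing $\bar\mu_{S',v}=N^{-1}\sum_w\mu_{S'}^{vw}$, we get
$$\big|\bar\mu_{S',v}[FF']-\mu_{S'}^\emptyset[F]\,\bar\mu_{S',v}[F']\big|\ll\|J\|_v+|J|(\log L)^{3-d}. \tag{7.11}$$

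*Step 5: decoupling.* Let $F$ be a fixed function of $(\eta_1,\eta_2,\eta_3)$ on a finite set $J$, with values in $[0,1]$. Let $\bar F$ and $\bar\Phi$ be the averages of $F$ and $\Phi^+$ over $\eta_2$ and $\eta_3$. By (7.10) for $\eta_2$, and independence for $\eta_3$,
$$\mathbf n[F\Phi]=\bar\mu_{S,y}[\bar F\bar\Phi]+o(1).$$

Let $S^\circ$ be $S$ with its edges in $\Lambda'$ removed, and define $\Upsilon(J',v)=\bar\mu_{S^\circ\cup J',v}[\bar\Phi]$. Applying (7.11) repeatedly to the indicator that one edge is absent gives, for $J',J''$ in $\Lambda'$,
$$|\Upsilon(J',v)-\Upsilon(J'',v)|\ll\|J'\triangle J''\|_v+o(1).$$
Decomposing according to the first lattice edge present at $v$ gives $\Upsilon=W\Upsilon+o(1)$. Here we use that the field changes each step weight by a factor $1+O(1/N)$, and that the sets with no lattice edge at $v$ have mass $O(1/N)$. So (3.6) applies. Along a subsequence there is a constant $c_*$ such that, for every fixed walk $\gamma$ from $y$,
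$$\bar\mu_{S\cup\tilde\gamma,\gamma^+}[\bar\Phi]\to c_*\,a(S_\infty\cup\tilde\gamma,\gamma^+).$$

Now decompose $\bar\mu_{S,y}[\bar F\bar\Phi]$ according to the first $i$ steps $\gamma$ of the walk from $y$, and apply (7.11) to the remainder. This gives
$$\limsup_{L\to\infty}\big|\mathbf n[F\Phi]-c_*\ell_i\big|\ll\sum_{|\gamma|=i}\rho^\infty_{(S_\infty,y)}(\gamma)\,\|J\|_{\gamma^+}, \tag{7.12}$$
where
$$\ell_i=\sum_{|\gamma|=i}\rho^\infty_{(S_\infty,y)}(\gamma)\,a(S_\infty\cup\tilde\gamma,\gamma^+)\lim_{L\to\infty}\mu^\emptyset_{S\cup\tilde\gamma}\big[\bar F(\gamma\cup\cdot)\big].$$
The last limit exists and depends only on $S_\infty$, $\gamma$ and $F$. Indeed, by inclusion–exclusion, local probabilities of sourceless configurations are combinations of ratios of partition functions, and these converge as in Lemma 3.1(iv). Also $0\le\ell_i\le a(S_\infty,y)$.

By (3.2), the right side of (7.12) is summable in $i$. Hence $\mathbf n[F\Phi]\to c_*\ell(F)$, where $\ell(F)=\limsup_i\ell_i$. If $a(S_\infty,y)=0$, then $\ell(F)=0$. Otherwise, the case $F=1$ and (7.9) give $2c_*=\lim\langle Y^2;Y\rangle_{S,h}$. In both cases
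$$\mathbf n[F\Phi]=\tfrac12\ell(F)\langle Y^2;Y\rangle_{S,h}+o(1).$$
Take $F=F_t$ and let $t\to\infty$. With (7.8), this proves (7.5), with $b_e$ the average of $\limsup_t\ell(F_t)$ over the two orientations of $e$.

*Step 6: conclusion.* Integrating (7.5) in $k$ and multiplying by $\zeta_S$ gives
$$N\langle\sigma_e;e^{kY}\rangle_S=b_e(S_\infty)\langle Y^2;e^{kY}\rangle_S+o(1).$$
The left side has non-negative Taylor coefficients, so Vitali's theorem yields the relation in (iii), with $b_e$ evaluated at $S_\infty$.

It remains to check that $b_e$ is continuous. The tree diagram bound gives $m_2-m_1^2\ge2m_1^2(1-m_1^2)$ for $S=\emptyset$. This is bounded away from zero at $z=z_c-K/N$ for large fixed $K$. At that fugacity, $b_e(S_\infty)$ is the limit of $N\langle\sigma_e;Y^2\rangle_S/(m_2-m_1^2)$ along every sequence $S\to S_\infty$ with $|S|=o(N)$. Continuity follows by a diagonal argument. ∎

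## 8. Proof of Lemma 3.1

(i) Let $e$ be an edge at $x$. Suppose that a set of deleted edges on $\mathbb T$ and a set on $\mathbb Z^d$ agree in $x+\Lambda_{L/3}$. It suffices to show that $\langle\sigma_e\rangle$ on the torus is at least its critical value on $\mathbb Z^d$, minus $C/N$. We weaken the model on $\mathbb Z^d$ in three stages, estimating the cost by (3.5) and (K1).

1. Lower all fugacities to $z\wedge z_c$. This costs $O(N^{-1}\sum U^2)=O(1/N)$.
2. Lower those outside $x+\Lambda_{L/9}$ to at most $z_c-L^{-3/2}$. This costs $O(L^{-3/2}L^{4-d})$, which is $O(L^{-d/2})=O(1/N)$ since $d\ge5$.
3. Delete the edges leaving $x+\Lambda_{L/3}$. Apply the Simon–Lieb inequality in a box of radius $L/9$ around an endpoint of such an edge. With (K1), it bounds the correlation with either endpoint of $e$ by $CL^de^{-cL^{1/4}}$. The cost is therefore negligible.

The remaining model is dominated by the torus model, by Griffiths' inequality.

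(ii) Let $z'=z_c(1-1/(2n))$. By Griffiths' inequality, a critical step weight on $\mathbb Z^d$ is at most $z_c/z'$ times the weight at $z'$. If $\epsilon_0$ is small, then $(1-1/n)e^{C/N}\le z'/z_c$.

Keep track of the unwrapped position $\hat x$. Let $\psi(S,\hat x)$ be the two-point function between $\hat x$ and a fixed $w$ on $\mathbb Z^d$, at fugacity $z'$, with all lifts of $S$ deleted. Deleting the other lifts of newly examined edges can only lower it. So (3.1) and part (i) give
$$\psi\ge(1-1/n)W\psi+4^{-d}\,\mathbf 1(\hat x=w).$$
Iterate this and bound $\psi$ by (K1). In (L) the same argument applies with no lifting.

(iii) In (L) this is (K1), and in (H) it follows from (K1)–(K3). In (C), apply (3.4) to $G_S(x,y)$ with $n=\epsilon_0N$. With $U'=U+1/N$ and convolution on the torus, part (ii) gives $G\ll U'+N^{-1}U'*G$. We have $N^{-2}\chi\ll1/N$ and $U*U'\ll L^2U'$. Hence $K=\max G/U'$ satisfies $K\ll1+KL^2/N$, and $L^2/N\to0$.

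(iv) By (3.5) and (iii), deleting the edges leaving $x+\Lambda_r$ changes $\langle\sigma_e\rangle_S$ by $O(r^{3-d})+o(1)$, uniformly in $S$, for each edge $e$ at $x$. The resulting expectation depends on finitely many edges and is continuous in $z$.

(v) The walks visiting an endpoint of $e$ have mass $O(U(e-x)+n/V)$ under either measure, by splitting at the visit and using (ii). For any other walk, (3.5) and (iii) give
$$0\le\rho_{(S\cup e,x)}(\gamma)-\rho_{(S,x)}(\gamma)\ll\rho_{(S\cup e,x)}(\gamma)\sum_i\big[U(\gamma_i-e)^2+1/V\big].$$
Splitting at $i$ and using (ii) bounds their total contribution by $C(U*U^2)(e-x)+Cn/V$, as required.

(vi) After reducing $\epsilon_0$ we may use (ii) with $2n$, which shows that $|\gamma|/n$ is tight. Restrict to $|\gamma|\le Kn$, and let $\hat\gamma$ be the lift of $\gamma$. Splitting at $i$ and $j$, and using (ii) on dyadic ranges of $j-i$, we obtain
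$$\sum_\gamma A_n(\xi,\gamma)\,\frac1{n^2}\sum_{i<j\le|\gamma|}\frac{|\hat\gamma_j-\hat\gamma_i|^8}{(j-i)^4}\ll1 .$$
By the Garsia–Rodemich–Rumsey inequality [10], the Hölder norms of exponent $1/4$ of the rescaled paths are tight.

Splitting at one time shows that the edges at distance more than $r$ from $\gamma^+$ contribute at most
$$C\sum_{|y|>r-1}(U(y)+n/V)\,U(y)\ll r^{4-d}+nL^2/V$$
to the mean of $\|\tilde\gamma\|_{\gamma^+}$. The last term tends to zero, and it is absent on $\mathbb Z^d$ and for the lift. The environments are therefore tight.

By (ii), a coordinate hyperplane at distance $l$ from $x$ carries endpoint mass $O(n^{-1/2}e^{-cl/\sqrt n})$. So the sites within distance $r$ of the seam carry mass $O(r/\sqrt n+r/L)$.

Finally, in (L) the mean of $\|S\|_{\gamma^+}$ is $O\big(\sum_{e\in S}U(e-x)\wedge n^{-1}\big)$. This tends to zero uniformly over precompact sets of environments. ∎
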